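# The Steklov spectrum does not determine the number of boundary components

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct two compact connected smooth Riemannian manifolds with the same Steklov spectrum and different numbers of boundary components. This answers a question of Girouard and Polterovich. It also gives Steklov isospectral manifolds whose boundaries are not Laplace isospectral, answering a question of Girouard, Parnovski, Polterovich and Sher.

## 1. Introduction

The Steklov eigenvalues of a compact Riemannian manifold $\Omega$ with boundary are the numbers $\sigma$ for which
$$\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega$$
has a nonzero solution. All spectra are counted with multiplicity.

### Previous results

Girouard, Parnovski, Polterovich and Sher [GPPS] proved that the Steklov spectrum of a surface determines the number and the lengths of its boundary components. They also showed, with disconnected examples, that in dimension three it does not determine the areas of the individual components. The number of components is the same in those examples. Two questions were left open in dimensions $n\ge 3$.

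1. Is the number of boundary components a Steklov spectral invariant? ([GPPS, §1.3]; Open Problem 1 in [GP].)
2. Do there exist Steklov isospectral manifolds whose boundaries are not Laplace isospectral? ([GPPS, §1.4].)

The spectrum determines the volume and total mean curvature of the boundary [PS], and it determines balls among smooth Euclidean domains [PS, Sp]. Isospectral manifolds have been obtained from cylinders over isospectral closed manifolds [CEG], and from the Sunada and torus action methods [GHW]. Isospectral plane domains were found recently [HST]. All these constructions give Laplace isospectral boundaries, and hence equal numbers of boundary components.

For the magnetic Steklov problem on surfaces, Cekić and Siffert [CS] showed that eigenvalue *asymptotics* need not detect the number of components. To my knowledge, both questions above have remained open.

### The new result

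**Theorem.** Let $n\ge3$ and $N\ge1$. There exist compact connected $C^\infty$ Riemannian $n$-manifolds $\Omega_1,\Omega_2$ with smooth boundary and identical Steklov spectra, such that $\partial\Omega_1$ has $18N$ components and $\partial\Omega_2$ has $20N$ components.

The two boundary Laplacians have kernels of different dimensions. So in every dimension $n\geq 3$ the answer to the first question is no, and the answer to the second is yes.

The examples have a common finite Riemannian cover and are non-orientable. We make no claim about the questions restricted to orientable manifolds or Euclidean domains.

### Method

The strategy has a loose parallel in the work of Gilkey, Kirsten and Park [GKP] on eta invariants. They enlarge their problem to a class of operators with arbitrary zeroth-order terms, related by operations such as spectral shifts and conformal changes. They then compute, in a separable model, how the eigenvalues respond to a boundary term. Our argument has two similar steps, but we treat the boundary term as an unknown and solve for it. None of their formulas is needed.

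Section 2 reduces the theorem to a problem on a surface with a flat line bundle and an arbitrary boundary potential. Suppose that two boundary circles carry the constant potentials $0$ and $\frac12$. For periodic sections the model spectrum is
$$\{0,1,1,2,2,\dots\}\cup\{\tfrac12,\tfrac32,\tfrac32,\dots\},$$
and for antiperiodic sections it is
$$\{\tfrac12,\tfrac12,\tfrac32,\tfrac32,\dots\}\cup\{1,1,2,2,\dots\}.$$
These differ in only one entry, although the associated double covers have different numbers of components.

We add eight auxiliary boundary pieces, which correct this entry and absorb the infinitely many errors caused by making the surface connected. Sections 3–5 treat $N=1$, and Section 6 treats general $N$.

## 2. Reduction to a surface

Let $X$ be a compact connected Riemannian surface with corners, with $\partial X=S\cup W$. Both parts are nonempty and they meet only at the corners. We assume that the metric is a product near $W$, and that each corner has a neighbourhood isometric to a neighbourhood of a corner of a flat rectangle. The double of $X$ along $W$ is then a smooth Riemannian surface with smooth boundary. Call a function on $X$ or on $S$ *admissible* if its even extension to the double is smooth.

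Let $\gamma>0$ be admissible on $X$, with $\gamma=1$ on $S$. A character $\chi:\pi_1X\to\{\pm1\}$ defines a flat real line bundle $L_\chi$. Let $\Lambda_\chi$ be the self-adjoint operator on $L^2(S;L_\chi)$ with quadratic form
$$\langle\Lambda_\chi f,f\rangle=\min\Big\{\int_X\gamma|du|^2:\ u\in H^1(X;L_\chi),\ u|_S=f\Big\},\qquad f\in H^{1/2}. \tag{2.1}$$
It has compact resolvent.

**Proposition 1.** Let $\chi_1,\chi_2$ be distinct nontrivial characters, and let $V$ be a real admissible function on $S$. Suppose that $\Lambda_{\chi_1}+V$ and $\Lambda_{\chi_2}+V$ are isospectral. Then for each $n\ge3$ there are compact connected smooth Steklov isospectral $n$-manifolds $\Omega_1,\Omega_2$ with
$$\#\pi_0(\partial\Omega_i)=\#\pi_0(S)+\#\{\text{components of $S$ on which $\chi_i$ is trivial}\}.$$

*Proof.* The construction is a variant of Sunada's method [Su], in which symmetry matches all fibre modes except the constant one.

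Let $\widetilde X\to X$ be the connected $\mathbb Z_2^2$-cover defined by $(\chi_1,\chi_2)$. Let $g_i$ be the nontrivial deck transformation with $\chi_i(g_i)=1$. Let $Y$ be the double of $\widetilde X$ along the preimage of $W$, with reflection $\tau$. Then $g_1,g_2,\tau$ are commuting isometric involutions of the connected smooth surface $Y$. Both $g_i$ and $g_i\tau$ act freely, since they induce $g_i$ on $Y/\tau=\widetilde X$. Lift $\gamma$ and $V$ to $Y$.

*Removing the potential.* Let $\lambda_*$ be the minimum of
$$\Big(\int_Y\gamma|du|^2+\int_{\partial Y}Vu^2\Big)\Big/\int_{\partial Y}u^2 .$$
Taking an absolute value and averaging over the group gives an invariant minimizer $c\ge0$. It is smooth and satisfies $\operatorname{div}(\gamma\nabla c)=0$ and $\partial_\nu c=(\lambda_*-V)c$. By the strong maximum principle and Hopf's lemma, $c>0$ on all of $Y$. Integration by parts gives
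$$\int_Y\gamma c^2|du|^2=\int_Y\gamma|d(cu)|^2+\int_{\partial Y}(V-\lambda_*)(cu)^2. \tag{2.2}$$

*The manifolds.* Put $m=n-2$, $\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$ and $\rho=(\gamma c^2)^{1/m}$. Give $Y\times\mathbb T^m$ the metric $g_Y+\rho^2|dy|^2$. The maps
$$\hat g_i(p,y)=(g_ip,-y),\qquad \hat\tau(p,y)=(\tau p,\ y+(\pi,0,\dots,0))$$
are commuting isometric involutions. None of $\hat g_i,\hat\tau,\hat g_i\hat\tau$ has a fixed point. Hence
$$\Omega_i=(Y\times\mathbb T^m)/\langle\hat g_i,\hat\tau\rangle$$
is a compact connected smooth Riemannian manifold with boundary.

The torus is connected, so the components of $\partial\Omega_i$ correspond to those of $\partial Y/\langle g_i,\tau\rangle$. This quotient is the double cover of $S$ defined by $\chi_i$, which gives the stated count.

*The spectra.* Separate variables on the torus. The frequency $\xi\in\mathbb Z^m$ gives the Rayleigh quotient
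$$\int_Y\rho^m\big(|du|^2+|\xi|^2\rho^{-2}u^2\big)\Big/\int_{\partial Y}\rho^mu^2. \tag{2.3}$$

For $\xi\neq0$, the function $u\cos(\xi\cdot y)+v\sin(\xi\cdot y)$ descends to $\Omega_i$ exactly when $u$ is $g_i$-even, $v$ is $g_i$-odd, and both have $\tau$-parity $(-1)^{\xi_1}$. Thus the pair $\pm\xi$ contributes one copy of the spectrum of (2.3) on all functions of that $\tau$-parity. This contribution does not depend on $i$.

For $\xi=0$ we get the functions invariant under $g_i$ and $\tau$. According to their parity under $g_{3-i}$, these are functions on $X$ or sections of $L_{\chi_i}$. By (2.2), and since $\rho^m=c^2$ on $\partial Y$, they contribute
$$\operatorname{Spec}(\Lambda_{\rm triv}+V-\lambda_*)\ \sqcup\ \operatorname{Spec}(\Lambda_{\chi_i}+V-\lambda_*).$$
By hypothesis this does not depend on $i$ either. ∎

## 3. A connected surface with almost independent ends

We use ten labels:
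$$\mathcal E=\{A,B\}\cup\{C_{s,\varsigma}:\ s\in\{0,\tfrac12,1,\tfrac32\},\ \varsigma=\pm\}.$$
Put $S_A=S_B=\mathbb R/2\pi\mathbb Z$, and $S_e=[0,\pi]$ for the other eight labels. Build $X$ from the following pieces, using pairwise disjoint attaching sets.

* **Nodes** $Z_e$, $e\in\mathcal E$. The node is an annulus for $e=A,B$ and a disc otherwise.
* **Ends** $S_e\times[0,T]$, flat, with coordinates $(\theta,r)$. We attach $S_e\times\{T\}$ to the inner circle of $Z_e$ if $e=A,B$, and to a boundary arc of $Z_e$ otherwise.
* **Loops** $J_{e,1},J_{e,2}$. Each is a flat rectangle $[0,\pi]\times[0,1]$, attached to the outer boundary of $Z_e$ along both sides of length $\pi$.
* **Links.** Nine further such rectangles join the ten nodes in a chain.

Let $S=\bigsqcup_e S_e\times\{0\}$, and let $W$ be the closure of the rest of the boundary. Give each node a metric that has right-angled corners at the endpoints of the attaching arcs, is a product near each side, and gives the attaching sets the correct lengths. Then $X$ satisfies the assumptions of Section 2.

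The group $\pi_1X$ is free, with one generator for each of the twenty loops and one for each of $S_A,S_B$. Define $\chi_i=-1$ on the generators for $J_{e,i}$ and $\chi_i=1$ on those for $J_{e,3-i}$. On $S_A$ and $S_B$ put $\chi_1=-1$ and $\chi_2=1$.

Let $\mathcal E_i$ be the set of $e$ for which $\chi_i$ is trivial on $S_e$. Then $\mathcal E_1=\mathcal E\setminus\{A,B\}$ and $\mathcal E_2=\mathcal E$. The counts in Proposition 1 are therefore $18$ and $20$.

Write $\Lambda_i=\Lambda_{\chi_i}$. On $L^2(S;L_{\chi_i})$ let $|D|=\sqrt{-\partial_\theta^2}$, with Neumann conditions on the intervals, and put
$$\Theta=e^{-2|D|}.$$
For $e\in\mathcal E_i$, let $\Pi_e$ be the orthogonal projection onto the constants on $S_e$.

**Lemma 2.** Let $\varepsilon>0$. There are a length $T$ and a family of admissible weights $\gamma_h>0$, equal to $1$ on $S$, with the following properties. The family depends continuously, in the uniform norm, on parameters $h_{e,i}\in[-7,-\frac14]$ $(i=1,2;\ e\in\mathcal E_i)$, and
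$$\Lambda_i=8+|D|+\sum_{e\in\mathcal E_i}h_{e,i}\Pi_e+\Theta K_i\Theta,\qquad K_i=K_i^*,\quad\|K_i\|\le\varepsilon. \tag{3.1}$$

*Proof.* For $e\in\mathcal E_i$, define $\kappa_{e,i}>0$ by
$$\frac18+\frac1{\kappa_{e,i}}=\frac1{8+h_{e,i}},$$
and put $\kappa_{A,1}=\kappa_{B,1}=1$. Using a partition of unity, choose an admissible $\gamma_h^0>0$, continuous in $h$, which equals

* $(1+8r)^2$ on the ends,
* $|S_e|\kappa_{e,i}/(4\pi)$ on $J_{e,i}$,
* $1/T$ on the links.

Choose an admissible $\zeta\ge0$ that vanishes exactly on the ends, loops and links. Put $\gamma_h=\gamma_h^0+R\zeta$. We choose first $T$ and then $R$ large.

*Nonconstant modes.* Let $\Lambda^{\rm N}$ and $\Lambda^{\rm D}$ be the operators defined as in (2.1) on the ends alone, with a free or a zero condition at $r=T$, respectively. Restriction and extension by zero show that
$$\Lambda^{\rm N}\le\Lambda_i\le\Lambda^{\rm D}.$$
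On an end, $\operatorname{div}(\gamma\nabla u)=0$ holds exactly when $(1+8r)u$ is harmonic. So on a mode of frequency $j\ge\frac12$ the eigenvalues of $\Lambda^{\rm D}$ and $\Lambda^{\rm N}$ are
$$8+j\coth jT,\qquad 8+j\,\frac{\tanh jT-q}{1-q\tanh jT},\qquad\text{where } q=\frac{8}{j(1+8T)}.$$
For $T\ge4$ we have $q\le\frac12$, and both eigenvalues equal $8+j+O(je^{-2jT})$. On constants the eigenvalues are $8+1/T$ and $0$.

Put $\Pi=\sum_{e\in\mathcal E_i}\Pi_e$ and $F=\Lambda_i-\Lambda^{\rm N}$. Since $0\le F\le\Lambda^{\rm D}-\Lambda^{\rm N}$, the operator $F$ is bounded uniformly in $T,R,h$. Moreover
$$\|F^{1/2}(1-\Pi)\Theta^{-1}\|^2\le C\sup_{j\ge1/2}je^{(4-2T)j}\longrightarrow0\qquad(T\to\infty).$$
We also have $\Theta\Pi=\Pi$ and $\Pi F\Pi=\Pi\Lambda_i\Pi$. Splitting $F$ into blocks with respect to $\Pi$ gives
$$\Lambda_i=(8+|D|)(1-\Pi)+\Pi\Lambda_i\Pi+\Theta K_i'\Theta, \tag{3.2}$$
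where $\|K_i'\|\to0$ as $T\to\infty$, uniformly in $R$ and $h$.

*Constant modes.* Let $f=\Pi f$ have values $f_e$. As $R\to\infty$, the quantity $\langle\Lambda_if,f\rangle$ increases to the least $\gamma_h^0$-energy $\mathcal Q(f)$ of an extension with $du=0$ on all nodes. Indeed, $\mathcal Q(f)$ is an upper bound. The minimizers are therefore bounded in $H^1$, and any weak limit satisfies $\zeta\,du=0$. Lower semicontinuity gives the reverse inequality.

A section with $du=0$ on the nodes equals a constant $v_e$ on $Z_e$ if $e\in\mathcal E_i$. It vanishes on the other nodes, where we put $v_e=0$. Minimizing separately on each end and each rectangle gives
$$\mathcal Q(f)=\min_v\Big\{\sum_{e\in\mathcal E_i}|S_e|\big[(8+\tfrac1T)(f_e-v_e)^2+\kappa_{e,i}v_e^2\big]+\frac\pi T\sum_{\text{links }ee'}(v_e\pm v_{e'})^2\Big\}.$$
The term with $\kappa_{e,i}$ comes from $J_{e,i}$, along which the section passes from $v_e$ to $-v_e$. The signs on the links depend only on the chosen trivializations.

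As $T\to\infty$, $\mathcal Q(f)$ tends to $\sum_e|S_e|(8+h_{e,i})f_e^2$, uniformly in $h$ and in $\|f\|\le1$. For fixed $T$, the convergence as $R\to\infty$ is uniform on the same compact set, by Dini's theorem. So we can make $\Pi\Lambda_i\Pi$ as close as we wish to $\sum_e(8+h_{e,i})\Pi_e$, uniformly in $h$. Together with (3.2), this proves (3.1). ∎

## 4. The model operator on one end

Put $\omega(x)=e^{-|x|}(1+|x|)^{-2}$. We use the elementary inequalities
$$\omega(x)\omega(y)\le\omega(x+y),\qquad \sum_{l\in\mathbb Z}\omega(l)\omega(l'-l)\le C\omega(l')\quad(l'\in\mathbb Z), \tag{4.1}$$
and $\omega(x+y)\le e^{-y}\omega(x)$ for $x,y\ge0$. In Sections 4 and 5 all constants, including those in $O(\cdot)$ and $\asymp$, are absolute.

For $\alpha\in\{0,\frac12\}$, let $\mathcal H_\alpha^+$ and $\mathcal H_\alpha^-$ be the closed spans of $\cos k\theta$ and of $\sin k\theta$, respectively, for $k\in\alpha+\mathbb Z$. The inner product is the mean over $[0,4\pi]$. Up to normalization:

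* $L^2[0,\pi]=\mathcal H_0^+$;
* periodic sections on a circle form $\mathcal H_0^+\oplus\mathcal H_0^-$;
* antiperiodic sections form $\mathcal H_{1/2}^+\oplus\mathcal H_{1/2}^-$.

Take real numbers $b_l$ $(l\ge1)$ with $|b_l|\le t\,\omega(l)$, and take $h\in[-7,-\frac14]$. Put
$$\beta(\theta)=2\sum_{l\ge1}l\,b_l\cos l\theta,\qquad M=|D|+\beta+h\Pi. \tag{4.2}$$
Here $\Pi$ is the projection onto constants in $\mathcal H_0^+$, and is zero in the other three spaces. The function $\beta$ is smooth and even, so $M$ acts in each of the four spaces.

Since $\|\beta\|_\infty=O(t)$, for small $t$ the spectrum of $M$ in $\mathcal H_\alpha^\pm$ is simple. It consists of eigenvalues $\lambda_k^\pm=k+O(t)$ for $0<k\in\alpha+\mathbb Z$. In $\mathcal H_0^+$ there is one further eigenvalue $\lambda_0=h+O(t)$.

**Lemma 3.** For all sufficiently small $t$, the following hold uniformly in $k>0$.

**(a)** $\lambda_k^\pm=k\pm2k\,b_{2k}+O(t^2k\,\omega(2k))$.

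**(b)** $\lambda_k^++\lambda_k^-=2k+O(t^2\omega(k)^2)$.

**(c)** A unit eigenfunction $\varphi$ for $\lambda_k^\pm$ satisfies $\|\Theta\varphi\|\le C\omega(k)$.

**(d)** If $k$ is an integer and $h,h'\in[-7,-\frac14]$ satisfy $h-h'\ge1$, then
$$0\le\lambda_k^+(h)-\lambda_k^+(h')\le C\big(|b_k|+t^2\omega(k)\big)^2 .$$
If also $|b_k|\ge Ct^2\omega(k)$, this difference is at least $b_k^2/C$.

Thus $b_{2k}$ controls the position of $\lambda_k^+$, and $b_k$ controls its sensitivity to $h$.

*Proof.* We use the gauge transformation familiar from the spectral theory of first-order operators on a circle; compare [R]. Let $\Phi=2\sum b_l\sin l\theta$, so that $\Phi'=\beta$, and write $w=e^{-i\Phi}=\sum_{l\in\mathbb Z}w_le^{il\theta}$. The $w_l$ are real. The exponential series and (4.1) give
$$w_0=1+O(t^2),\qquad w_{\mp l}=\pm b_l+O(t^2\omega(l))\quad(l\ge1). \tag{4.3}$$

With $D=-i\partial_\theta$ we have $(D+\beta-k)(e^{ik\theta}w)=0$. The operator $|D|-D$ equals $2|D|$ on negative frequencies and vanishes on the others. Hence
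$$(|D|+\beta-k)(e^{ik\theta}w)=\sum_j2j\,w_{-k-j}\,e^{-ij\theta}.$$
Here and below $j$ runs over the positive elements of $k+\mathbb Z$.

Put $\psi^+=\sqrt2\cos(k\theta-\Phi)$ and $\psi^-=\sqrt2\sin(k\theta-\Phi)$. Put also $e_j^+=\sqrt2\cos j\theta$ and $e_j^-=\sqrt2\sin j\theta$. Taking real and imaginary parts gives
$$(|D|+\beta-k)\psi^\pm=\pm\sum_j2j\,w_{-k-j}\,e_j^\pm. \tag{4.4}$$
Directly from the definitions,
$$\langle\psi^\pm,e_j^\pm\rangle=w_{j-k}\pm w_{-j-k},\qquad\langle\psi^+,1\rangle=\sqrt2\,w_{-k},$$
$$\|\psi^\pm\|^2=1\pm(w^2)_{-2k}=1+O(t\omega(2k)).$$
So the residual $\varrho^\pm=(M-k)\psi^\pm$ satisfies
$$\|\varrho^\pm\|=O(t\omega(k)),\qquad\langle\varrho^\pm,\psi^\pm\rangle=\pm\Sigma_k+O(t^2\omega(k)^2),$$
where
$$\Sigma_k=\sum_j2j\,w_{-k-j}w_{j-k}=2k\,b_{2k}+O(t^2k\,\omega(2k)). \tag{4.5}$$
In (4.5) the main term comes from $j=k$. The other terms with $j\le2k$ are bounded using (4.1). For $j>2k$ use $\omega(k+j)\le\omega(2k)$ and $j\le2(j-k)$.

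Drop the superscripts and write $\psi=\varphi+\eta$, where $\varphi$ is the orthogonal projection of $\psi$ onto the eigenspace of $\lambda=\lambda_k^\pm$. The rest of the spectrum in $\mathcal H^\pm_\alpha$ is at distance at least $\frac12$ from $k$. Therefore
$$\|\eta\|\le2\|\varrho\|=O(t\omega(k)),\qquad\|\varphi\|^2=1+O(t\omega(2k)).$$
Now $\langle\varrho,\psi\rangle=(\lambda-k)\|\varphi\|^2+\langle\varrho,\eta\rangle$. Since $k\,\omega(2k)^2\le C\omega(k)^2$, we obtain
$$\lambda_k^\pm=k\pm\Sigma_k+O(t^2\omega(k)^2).$$
This proves (b). It also proves (a), because $\omega(k)^2\le\omega(2k)$.

For (c), the coefficient of $e^{ik\theta}w$ at any frequency $\xi$ is $O(\omega(\xi-k))=O(\omega(k)/\omega(\xi))$. Thus $\|\Theta\psi\|=O(\omega(k))$. The same bound holds for $\|\Theta\eta\|$, and $\|\varphi\|\asymp1$.

For (d), take the mean of $M\varphi=\lambda\varphi$, and then the mean of (4.4):
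$$(\lambda-h)\langle\varphi,1\rangle=\langle\beta\varphi,1\rangle=\langle\beta\psi^+,1\rangle+O(t^2\omega(k))=\sqrt2\,k\,w_{-k}+O(t^2\omega(k)).$$
By first-order perturbation theory and (4.3),
$$\frac{\partial\lambda_k^+}{\partial h}=\frac{\langle\varphi,1\rangle^2}{\|\varphi\|^2}=\frac{2k^2}{(\lambda-h)^2\|\varphi\|^2}\big(b_k+O(t^2\omega(k))\big)^2 .$$
The prefactor is $\asymp1$. Integrating in $h$ proves (d). ∎

## 5. Exact matching of the spectra

**Proposition 4.** There are $T$, a weight $\gamma$ and an admissible $V$ such that, on the surface of Section 3, the operators $\Lambda_1+V$ and $\Lambda_2+V$ are isospectral.

Fix a sufficiently small absolute constant $a>0$, and apply Lemma 2 with $\varepsilon=a^{17}$.

### 5.1. Parameters

Define numbers $s_e$ and $z_{e,i}$ by the following table.

| $e$ | $s_e$ | $z_{e,1}$ | $z_{e,2}$ |
|---|---|---|---|
| $A$ | $0$ | none | $-2$ |
| $B$ | $1/2$ | none | $-5/2$ |
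| $C_{s,+}$ | $s$ | $-1-s$ | $-3-s$ |
| $C_{s,-}$, $s=0,\frac12$ | $s$ | $-3-s$ | $-1-s$ |
| $C_{s,-}$, $s=1,\frac32$ | $s$ | $-3-s$ | $1/2$ |

The unknowns are $y_e$ and $b_{e,l}$, for $e\in\mathcal E$ and $l\ge1$. They range over the product $\mathcal B$ of the following intervals:
$$|y_e|\le\tfrac1{10},\qquad
\begin{cases}a^7\omega(l)\le b_{e,l}\le a^5\omega(l)&\text{if $e\ne A,B$ and $l$ is odd},\\ |b_{e,l}|\le a^7\omega(l)&\text{otherwise.}\end{cases}$$
In the product topology, $\mathcal B$ is compact and metrizable.

Define $\beta_e$ from $(b_{e,l})_l$ by (4.2), and put
$$h_{e,1}=z_{e,1}-s_e,\qquad h_{e,2}=z_{e,2}-s_e+y_e,\qquad V|_{S_e}=s_e-8+\beta_e .$$
Then $V$ is admissible, all $h_{e,i}$ lie in $[-7,-\frac14]$, and
$$\varsigma\,(h_{e,1}-h_{e,2})\ge1\qquad\text{for }e=C_{s,\varsigma}. \tag{5.1}$$
With the weight $\gamma_h$, Lemma 2 gives
$$\Lambda_i+V=M_i+\Theta K_i\Theta,\qquad M_i=\bigoplus_{e\in\mathcal E}\big(s_e+|D|+\beta_e+h_{e,i}\Pi_e\big).$$
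The last term in the bracket is omitted if $e\notin\mathcal E_i$. Lemma 3 applies with $t=a^7$ on $A$ and $B$, and with $t=a^5$ on the other ends.

Let $\mu^i_1\le\mu^i_2\le\cdots$ be the eigenvalues of $M_i$, and let $\nu^i_1\le\nu^i_2\le\cdots$ be those of $\Lambda_i+V$. The functions $\gamma_h$ and $\beta_e$ depend continuously on the point of $\mathcal B$ in the uniform norm. By min–max, all these eigenvalues are continuous on $\mathcal B$. So are the labelled eigenvalues $\lambda_0,\lambda_k^\pm$ of each end. Put
$$\delta_j=(\nu_j^1-\mu_j^1)-(\nu_j^2-\mu_j^2).$$
We must find a point of $\mathcal B$ at which
$$\mu_j^2-\mu_j^1=\delta_j\qquad\text{for all }j. \tag{5.2}$$

### 5.2. Clusters

Each $M_i$ has exactly ten eigenvalues below $\frac34$, which we call *low*.

* For $M_1$ they are the eight eigenvalues $s_e+\lambda_0=z_{e,1}+O(a^5)$, and the two eigenvalues $\lambda^\pm_{1/2}$ of the end $A$.
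* For $M_2$ they are the ten eigenvalues $\ell_e:=s_e+\lambda_0=z_{e,2}+y_e+O(a^5)$.

The table shows that, as multisets,
$$\{z_{e,1}:e\in\mathcal E_1\}\sqcup\{\tfrac12,\tfrac12\}=\{z_{e,2}:e\in\mathcal E\}. \tag{5.3}$$

Every other eigenvalue has the form $s_e+\lambda_k^\pm$. It lies within $O(a^5)$ of its *level* $x=s_e+k\in\{1,\frac32,2,\dots\}$. The eigenvalues at level $x$ are as follows.

* $M_1$ has a pair $P_\pm=s_e+\lambda_k^\pm$, where $e$ is the one of $A,B$ for which $k=x-s_e$ is not an integer.
* $M_2$ has a pair $Q_\pm=s_e+\lambda_k^\pm$, where $e$ is the other one of $A,B$.
* For each sign $\varsigma$ there is exactly one end $C_{s,\varsigma}$ for which $k=x-s$ is a positive odd integer. It contributes an eigenvalue $U^i_\varsigma=s+\lambda_k^+$ to $M_i$, for $i=1,2$.
* If $x\ge2$, then for each $\varsigma$ there is exactly one end $C_{s,\varsigma}$ for which $k=x-s$ is a positive even integer. It contributes an eigenvalue $E^i_\varsigma=s+\lambda_k^+$ to $M_i$, for $i=1,2$. If $x<2$ there is no such end.

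In particular, level $x$ occupies the same four or six indices $j$ for both operators. In every case $k\ge\frac12$ and $0\le x-k\le\frac32$, so
$$\omega(k)\asymp\omega(x),\qquad k\,\omega(2k)\asymp x\,\omega(2x)\ge\omega(x)^2.$$

**Lemma 5.** Throughout $\mathcal B$ we have $\delta_j=O(a^{17})$ for $j\le10$, and $\delta_j=O(a^{17}\omega(x)^2)$ for $j$ at level $x$.

*Proof.* The first statement follows from $\|\Theta K_i\Theta\|\le\varepsilon$.

For the second, let $\nu(u)$ be the $j$-th eigenvalue of $M_i+u\,\Theta K_i\Theta$, for $0\le u\le1$, and let $f$ be a unit eigenvector. Let $\mathsf P$ be the spectral projection of $M_i$ for level $x$. It has rank at most six, so Lemma 3(c) gives $\|\Theta\mathsf P\|\le C\omega(x)$.

The rest of the spectrum of $M_i$ is at distance at least $\frac14$ from $\nu(u)$. The eigenvalue equation therefore gives $\|(1-\mathsf P)f\|\le4\varepsilon\|\Theta f\|$. Hence
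$$\|\Theta f\|\le C\omega(x)+4\varepsilon\|\Theta f\|,$$
and so $\|\Theta f\|=O(\omega(x))$.

By analytic perturbation theory [K, Ch. VII], $\nu(u)$ is continuous and piecewise analytic. Its derivative is $\langle K_i\Theta f,\Theta f\rangle=O(\varepsilon\,\omega(x)^2)$ for a suitable unit eigenvector $f$. Integrate over $u$. ∎

### 5.3. The equations

At level $x\ge2$ we aim to have both rows of the following array in increasing order. The last row gives names to the six numbers $\delta_j$ of this level, in order of increasing $j$.
$$\begin{array}{c|cccccc}
M_1&E^1_-&U^1_-&P_-&P_+&U^1_+&E^1_+\\
M_2&Q_-&E^2_-&U^2_-&U^2_+&E^2_+&Q_+\\ \hline
&\delta_{-,3}&\delta_{-,2}&\delta_{-,1}&\delta_{+,1}&\delta_{+,2}&\delta_{+,3}
\end{array} \tag{5.4}$$
For $x<2$ the rows are $(U^1_-,P_-,P_+,U^1_+)$ and $(Q_-,U^2_-,U^2_+,Q_+)$. In that case the four numbers $\delta_j$ are named $\delta_{-,2},\delta_{-,1},\delta_{+,1},\delta_{+,2}$. We then put $\delta_{\pm,3}=0$ and omit every term and equation involving $E$.

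The functions $\delta_{\varsigma,r}$ are defined and continuous on all of $\mathcal B$, whether or not the rows are in increasing order.

Put $G=a^8x\,\omega(2x)$ and $d=a^{12}\omega(x)^2$. Define continuous functions on $\mathcal B$ by
$$p_+=x+G,\qquad q_+=x+G+d,$$
$$p_-=P_++P_--p_+,\qquad q_-=Q_++Q_--q_+ .$$
Lemma 3(b), with $t=a^7$, gives
$$p_\varsigma=x+\varsigma G+O(a^{14}\omega(x)^2),\qquad q_\varsigma-p_\varsigma=\varsigma d+O(a^{14}\omega(x)^2). \tag{5.5}$$

At each level we impose the equations
$$P_+=p_+,\qquad Q_+=q_+,\qquad U^2_\varsigma=p_\varsigma+\delta_{\varsigma,1},\qquad E^1_\varsigma=q_\varsigma-\delta_{\varsigma,3}, \tag{5.6}$$
$$(U^1_\varsigma-U^2_\varsigma)+(E^1_\varsigma-E^2_\varsigma)=q_\varsigma-p_\varsigma-\delta_{\varsigma,1}-\delta_{\varsigma,2}-\delta_{\varsigma,3}. \tag{5.7}$$

For the low eigenvalues, fix a bijection $e\mapsto j(e)$ from $\mathcal E$ to $\{1,\dots,10\}$ that lists the $z_{e,2}$ in nondecreasing order. We impose
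$$\lambda^+_{1/2}=\tfrac12+a^8\quad\text{on the end }A, \tag{5.8}$$
$$\ell_e=\mu^1_{j(e)}+\delta_{j(e)}\qquad(e\in\mathcal E). \tag{5.9}$$

### 5.4. Existence of a solution

We assign one coordinate of $\mathcal B$ to each equation. We check that the left side minus the right side has opposite signs on the two faces of $\mathcal B$ where that coordinate is extreme, whatever the values of the other coordinates.

*Equations (5.6).* The left side is an eigenvalue $s_e+\lambda_k^+$. Assign $b_{e,2k}$. By Lemma 3(a), Lemma 5 and (5.5), the difference of the two sides is
$$2k\,b_{e,2k}+O(a^8k\,\omega(2k)).$$
It has opposite signs at $b_{e,2k}=\pm a^7\omega(2k)$.

*Equation (5.7).* Assign $b_{e,k}$, where $e$ and the odd integer $k$ are those of $U_\varsigma^i$. By (5.1) and Lemma 3(d) with $t^2=a^{10}$,
$$\varsigma(U^1_\varsigma-U^2_\varsigma)\asymp b_{e,k}^2,\qquad0\le\varsigma(E^1_\varsigma-E^2_\varsigma)\le Ca^{14}\omega(x)^2. \tag{5.10}$$
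Multiply (5.7) by $\varsigma$. The right side becomes $(1+O(a^2))\,a^{12}\omega(x)^2$. The left side is $O(a^{14}\omega(x)^2)$ when $b_{e,k}=a^7\omega(k)$, and is at least $a^{10}\omega(x)^2/C$ when $b_{e,k}=a^5\omega(k)$. So the signs are opposite.

*Equation (5.8).* Assign $b_{A,1}$. The difference is $b_{A,1}+O(a^8)$, and the faces are $b_{A,1}=\pm a^7\omega(1)$.

*Equations (5.9).* Assign $y_e$. By (5.3) the difference is $y_e+O(a^5)$, and the faces are $y_e=\pm\frac1{10}$.

Every coordinate has been assigned exactly once. On an end $C_{s,\varsigma}$, (5.6) uses all the even indices and (5.7) uses all the odd ones. On $A$ and $B$, (5.6) uses every coefficient except $b_{A,1}$.

The Poincaré–Miranda theorem [M] states that $r$ continuous real functions on a product of $r$ compact intervals have a common zero if the $i$-th function has opposite signs on the two $i$-th faces. Enumerate our coordinates, freeze all but the first $r$, and apply this theorem to the first $r$ equations. As $r\to\infty$, a subsequence of the resulting points converges in $\mathcal B$. By continuity, the limit solves all of (5.6)–(5.9). Fix this point.

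### 5.5. The solution satisfies (5.2)

*Low eigenvalues.* By (5.8) and Lemma 3(b), $\lambda^-_{1/2}=\frac12-a^8+O(a^{14})$ on $A$. The eight numbers $z_{e,1}$ are distinct and negative. So the consecutive gaps between $\mu_1^1,\dots,\mu_{10}^1$ are at least $a^8$. By Lemma 5, the sequence $\mu^1_j+\delta_j$, $j\le 10$, is increasing. By (5.9) it lists the low eigenvalues of $M_2$. This proves (5.2) for $j\le10$.

*Level $x$.* The first two equations in (5.6) imply $P_-=p_-$ and $Q_-=q_-$. For $x\ge2$, the remaining equations then give
$$U^2_\varsigma-P_\varsigma=\delta_{\varsigma,1},\qquad E^2_\varsigma-U^1_\varsigma=\delta_{\varsigma,2},\qquad Q_\varsigma-E^1_\varsigma=\delta_{\varsigma,3}. \tag{5.11}$$
For $x<2$ they give $U^2_\varsigma-P_\varsigma=\delta_{\varsigma,1}$ and $Q_\varsigma-U^1_\varsigma=\delta_{\varsigma,2}$. So each column of (5.4) has the required difference. It remains to show that both rows are increasing.

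On $e=C_{s,\varsigma}$, apply (5.6) at level $s+k$, together with (5.5), Lemma 3(a) and Lemma 5. For every integer $k\ge1$ this gives
$$2k\,b_{e,2k}=\varsigma\,a^8(s+k)\,\omega(2s+2k)+O(a^{10}k\,\omega(2k)).$$
Hence $|b_{e,l}|\asymp a^8\omega(l)$ for every even $l$. This is much larger than $t^2\omega(l)=a^{10}\omega(l)$, so the lower bound in Lemma 3(d) now applies to even indices too. With (5.10), we get
$$\varsigma(U^1_\varsigma-U^2_\varsigma)\ge a^{14}\omega(x)^2/C,\qquad\varsigma(E^1_\varsigma-E^2_\varsigma)\ge a^{16}\omega(x)^2/C. \tag{5.12}$$

By (5.11) and Lemma 5, the following hold up to errors $O(a^{17}\omega(x)^2)$:

* $U^1_\varsigma-P_\varsigma$ and $E^2_\varsigma-U^2_\varsigma$ equal $U^1_\varsigma-U^2_\varsigma$;
* $E^1_\varsigma-U^1_\varsigma$ and $Q_\varsigma-E^2_\varsigma$ equal $E^1_\varsigma-E^2_\varsigma$;
* for $x<2$, $Q_\varsigma-U^2_\varsigma$ equals $U^1_\varsigma-U^2_\varsigma$.

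By (5.12), all these differences have sign $\varsigma$. Finally, (5.5) shows that $P_\varsigma-x$ and $U^2_\varsigma-x$ have sign $\varsigma$.

So both rows of (5.4) are increasing, and (5.2) holds at every level. Therefore $\nu_j^1=\nu_j^2$ for all $j$, which proves Proposition 4. ∎

## 6. Proof of the theorem

For $N=1$, combine Propositions 1 and 4 with the counts $18$ and $20$ from Section 3.

For general $N$, take $N$ copies of the ten nodes with their ends and loops, and join all $10N$ nodes in one chain. Define $\chi_1,\chi_2$ on each copy as before. The proof of Lemma 2 is unchanged.

In copy number $r\in\{0,\dots,N-1\}$, add $r/(2N)$ to every $s_e$ and $z_{e,i}$, and restrict to $|y_e|\le1/(10N)$. The formulas for the $h_{e,i}$ are unchanged, and the model spectrum of that copy is translated by $r/(2N)$.

Distinct levels are now at least $1/(2N)$ apart, and so are the numbers $z_{e,i}$ of different copies. For small $a$, all $10N$ low eigenvalues lie below $1-1/(4N)$. Each cluster therefore belongs to a single copy, and Lemma 5 holds with constants depending on $N$.

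Impose (5.6)–(5.9) on every copy, with $j(e)$ ordering all $10N$ numbers $z_{e,2}$. Sections 5.4 and 5.5 apply as written once $a$ is small in terms of $N$. Proposition 1 then gives Steklov isospectral manifolds with $10N+8N=18N$ and $10N+10N=20N$ boundary components. ∎
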